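\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\clo}{\mathrm{S}^1}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dist}{\mathrm{dist}_{\infty}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ac}{1+\mathrm{ac}}
\newcommand{\bv}{1+\mathrm{bv}}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}{Corollary}
\newtheorem{qs}{Question}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}

\begin{document}

\title{Affine derivative, commutators, and simplicity\\ for groups of Sobolev diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

The algebraic structure of a group of diffeomorphisms depends in a delicate way on the regularity of its elements. Let $M$ be a connected smooth $n$-manifold without boundary, and consider the diffeomorphisms of a given class that are joined to the identity by a compactly supported isotopy. By an argument of Epstein \cite{Ep}, the group they form is simple as soon as it is perfect. Classical results show that this happens:

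\smallskip
\noindent - in class $C^\infty$, by Thurston \cite{Th};

\smallskip
\noindent - in class $C^r$ for $r\neq n+1$, by Mather \cite{Ma1,Ma2};

\smallskip
\noindent - in dimension one, for many classes defined by a modulus of continuity (see the account and extensions by Chang, Kim and Koberda \cite{CKK}).

\smallskip
In the opposite direction, Mather \cite{Ma3} found a non-perfect group right next to the exponent he had to exclude. If $f$ is a compactly supported $C^{\bv}$ diffeomorphism of the line or the circle (that is, $Df$ is continuous and has bounded variation), then $D\log Df$ is a signed measure. The total mass of its singular part defines a continuous homomorphism onto $\R$; see also \cite[\S7.4]{EN2}.

Mather's homomorphism vanishes on the closure of the smooth diffeomorphisms. It thus leaves open the case of the group $\Diff_c^{\ac}(M)$ of compactly supported, orientation-preserving diffeomorphisms with \emph{absolutely continuous} derivative. For the circle this is a Polish group, whereas the $C^{\bv}$ group carries no Polish group topology \cite{Co}. It is also the first member, $W^{2,1}$, of the family of Sobolev diffeomorphism groups, which includes the groups of $H^s$ diffeomorphisms of Ebin and Marsden \cite{EM}. We write $\Diff^{s,p}_c(M)_0$ for the group of $C^1$ diffeomorphisms of class $W^{s,p}$ that are joined to the identity by a $W^{s,p}$-continuous path of such maps, all supported in one compact set.

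\begin{qs}
Is $\Diff_c^{\ac}(\clo)$ simple? More generally, which of the groups $\Diff^{s,p}_c(M)_0$ are simple?
\end{qs}

We know of no earlier answer for the $C^{\ac}$ group, nor for the Ebin--Marsden groups. The goal of this work is to settle both cases. The answers are opposite. We start with the negative one, proved in \S\ref{s:A}.

\begin{thmintro}\label{t:A}
If $M$ is the circle or the line, then $\Diff_c^{\ac}(M)$ is not perfect. More precisely, it admits a homomorphism $\Theta$ onto a real vector space whose dimension is the continuum. This homomorphism extends to the group of $C^{\bv}$ diffeomorphisms.
\end{thmintro}

The map $\Theta$ is explicit: it records how slowly the truncations of $D^2f/Df$ exhaust the integral of this function. For instance, if $D^2f$ equals $1/(x\log^2x)$ on a right neighborhood of $0$ and is bounded elsewhere, then $f$ is not a product of commutators. Unlike Mather's homomorphism, $\Theta$ is invisible to the topology.

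\begin{corintro}\label{c:polish}
The Polish group $\Diff_c^{\ac}(\clo)$ has no closed normal subgroup other than itself and the trivial one. However, its commutator subgroup is meagre, and it admits discontinuous homomorphisms onto $\R$.
\end{corintro}

By contrast, every homomorphism from the group of circle homeomorphisms to a separable topological group is continuous \cite{RS}.

A second consequence concerns distortion. An element $f$ of infinite order in a group is \emph{distorted} if the word-length of $f^m$ is $o(m)$ in some finitely generated subgroup. Eynard-Bontemps and Militon \cite{EMi} showed that, in the group of $C^\infty$ circle diffeomorphisms, this amounts to having conjugates arbitrarily close to a rotation. In class $C^{\ac}$, the natural obstruction is the \emph{asymptotic distortion} of Navas \cite{Na},
$$\dist(f):=\lim_{m\to\infty}\frac{\mathrm{var}(\log Df^m)}{m}.$$
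It turns out not to be the only one.

\begin{corintro}\label{c:dist}
Every irrational rotation number is realized by a $C^{\ac}$ circle diffeomorphism $f$ such that $\dist(f)=0$ and $f$ is undistorted in the group of orientation-preserving $C^{\bv}$ diffeomorphisms.
\end{corintro}

The phenomenon of Theorem \ref{t:A} disappears when $p>1$, as we show in \S\ref{s:B}.

\begin{thmintro}\label{t:B}
Let $M$ be a connected $n$-manifold without boundary. Let $1<p<\infty$ and $s>1+n/p$, where $s$ is an integer unless $p=2$. Then $\Diff_c^{s,p}(M)_0$ is simple.
\end{thmintro}

There is no exceptional exponent here: $s=n+1$ is allowed. In \S\ref{s:C} we locate the exact integrability at which the behavior changes.

\begin{thmintro}\label{t:C}
Let $M$ be the circle or the line, and let $f\in\Diff_c^{\ac}(M)$. If
\begin{equation}\label{e:LlogL}
\int_M |D^2f|\,\log^+|D^2f|<\infty,
\end{equation}
then $f$ is a product of commutators in $\Diff_c^{\ac}(M)$. If $D^2f$ is bounded from above or from below, the converse holds as well.
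\end{thmintro}

Finally, in \S\ref{s:D} we adapt Mather's fixed point method to the remaining one-dimensional groups of integer order. This yields a complete list.

\begin{thmintro}\label{t:D}
Let $M$ be the circle or the line, $k\geq2$ an integer, and $1\le p<\infty$. Then $\Diff_c^{k,p}(M)_0$ is simple if and only if $(k,p)\neq(2,1)$.
\end{thmintro}

We use the framework of Eynard-Bontemps and Navas \cite{EN}. Following \cite{Na}, they treat $D^2f/Df$ as a cocycle for an isometric action on $L^1$ and study it modulo coboundaries. They then truncate exact solutions of the cohomological equation, and read invariants of $f$ in the defect created by the cuts. We study this cocycle for the whole group instead of a single map. We also truncate, but in the range instead of the domain, and we keep track of all truncation levels at once.

The other ingredients also have precedents. The tail integrals behind $\Theta$ are of the kind appearing in Davis' description of the rearrangements of Hardy space functions \cite{Da} and in Kalton's work on commutators of trace-class operators \cite{Ka}. The dichotomy between $p=1$ and $p>1$ has a linear counterpart: discontinuous rotation-invariant functionals exist on $L^1(\clo)$ (see \cite{Sa}), but not on $L^2(\clo)$ \cite{MS} nor on $L^p(\clo)$ for $1<p<\infty$ \cite{Bo}, and the last two results use random rotations. Infinite repetition goes back at least to Anderson \cite{An}, and was used with rapidly decreasing sequences of diffeomorphisms by Calegari and Freedman \cite{CF} and by Avila \cite{Av}.

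We do not compute the full abelianization of $\Diff_c^{\ac}(M)$, and we do not treat $p=1$ in higher dimension. These points are recorded as questions in the text.

\section{On the affine derivative}\label{s:affine}

In this section $M$ is the circle or the line. For $f\in\Diff_c^{\ac}(M)$ and $u\in L^1(M)$, we set
$$c(f):=\frac{D^2f}{Df},\qquad V(f):=\|c(f)\|_{L^1}=\mathrm{var}(\log Df),\qquad f^*u:=(u\circ f)\cdot Df.$$
The function $c(f)$ is the \emph{affine derivative} of $f$. The operator $f^*$ is an isometry of $L^1$, and the chain rule gives
\begin{equation}\label{e:cocycle}
c(fg)=c(g)+g^*c(f).
\end{equation}
Hence $V$ is subadditive, $V(f^{-1})=V(f)$, and
\begin{equation}\label{e:metric}
V(fg^{-1})=\|c(f)-c(g)\|_{L^1}.
\end{equation}
We also have $|\log Df|\le V(f)$, because $Df$ takes the value $1$. On the line, $V$ is unchanged by affine conjugacies. On the circle, the map $f\mapsto(f(0),c(f))$ is a homeomorphism from the Polish group $\Diff_c^{\ac}(\clo)$ onto the product of $\clo$ with the space of $L^1$ functions of zero mean. In particular, smooth diffeomorphisms are dense.

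\begin{lem}\label{l:complete}
Let $f_l\in\Diff_c^{\ac}(\R)$ be supported in a fixed compact interval. If $c(f_l)$ converges in $L^1$ to $u$, then $f_l$ converges in the $C^1$ topology to some $f\in\Diff_c^{\ac}(\R)$ with $c(f)=u$.
\end{lem}

\begin{proof}
The functions $\log Df_l(x)=\int_{-\infty}^xc(f_l)$ converge uniformly to $\int_{-\infty}^xu$.
\end{proof}

Let $L^1_c(M)$ denote the space of compactly supported integrable functions.

\begin{lem}\label{l:realize}
For each $u\in L^1_c(M)$ there is $f\in\Diff_c^{\ac}(M)$ such that $c(f)-u$ is bounded.
\end{lem}

\begin{proof}
On the circle, take $c(f)=u-\int u$. On the line, let $[a,b]$ contain the support of $u$, and let $f$ be a primitive of $x\mapsto\exp\int_a^xu$ on $[a,b]$. Extend $f$ to a compactly supported $C^1$ diffeomorphism that is smooth on $(-\infty,a]$ and on $[b,\infty)$.
\end{proof}

\noindent\textbf{\emph{Coboundaries.}} A function of the form $g^*u-u$, with $u\in L^1_c(M)$ and $g\in\Diff_c^{\ac}(M)$, will be called a \emph{coboundary}. By \eqref{e:cocycle}, the difference $c(fg)-c(f)-c(g)$ is one. Therefore, \emph{if a linear map $\Lambda$ on $L^1_c(M)$ vanishes on coboundaries, then $\Lambda\circ c$ is a group homomorphism.}

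According to \cite[\S1]{EN}, the number $\dist(f)$ is the $L^1$ distance from $c(f)$ to the coboundaries of the single map $f$. For the whole group, this distance carries no information. Indeed, on the circle, the coboundaries of rotations already span a dense subspace of the functions of zero mean. We must therefore look for a discontinuous $\Lambda$.

\section{On commutators and infinite repetition}\label{s:rep}

We write $G(M)$ for any one of the groups in Theorems \ref{t:A}, \ref{t:B} and \ref{t:D}, and $G:=G(\R^n)$. In dimension one, the isotopy condition is automatic for orientation-preserving maps, by convexity. The closed ball of radius $\rho$ about the origin is denoted $B_\rho$. On a compact set, a translation or a positive homothety agrees with a smooth element of $G$. Conjugating by such maps thus preserves classes modulo $[G,G]$.

We will use the following theorem of Mather \cite{Ma1}: \emph{for every integer $r\ge n+2$, the group of $C^r$ diffeomorphisms of $\R^n$ that are compactly isotopic to the identity is perfect.} If $r$ is also at least the order of the Sobolev class of $G$, this group is contained in $G$, hence in $[G,G]$.

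\medskip
\noindent\textbf{\emph{Sobolev spaces.}} Let $s,p$ be as in Theorem \ref{t:B}, and fix an integer $r\ge\max(s,n+2)$. We give $W:=W^{s,p}(\R^n)$ its usual translation-invariant norm $\|\cdot\|$, for which it is isometric to a subspace of an $L^p$ space. The same notation is used for vector-valued functions, and we put $|h|:=\|h-\id\|$ for a diffeomorphism $h$. We need three standard facts.

\begin{itemize}
\item[(S1)] The space $W$ embeds continuously in the bounded $C^1$ functions with bounded derivative, and $\|vw\|\le C\|v\|\|w\|$. Post-composition with smooth maps preserves the local class $W^{s,p}$. Translations act continuously on $W$, and $\|v(\lambda\,\cdot)\|\le\lambda^r\|v\|$ for $\lambda\ge1$. If $v$ is supported in $B_3$, then $\|v\|\le C\|v\|_{C^r}$.

\item[(S2)] The $C^1$ diffeomorphisms of class $W^{s,p}$ supported in a given ball form a topological group, and $(v,h)\mapsto v\circ h$ is continuous with values in $W$. See \cite{IKT} for $p=2$ and \cite{BB} for integer $s$. By continuity at $(0,\id)$ and linearity in $v$, there are $\eps_0>0$ and $C_0\geq1$ such that, for $v,h$ supported in $B_3$,
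\begin{equation}\label{e:comp}
|h|\le\eps_0\quad\Longrightarrow\quad\|v\circ h^{\pm1}\|\le C_0\|v\|.
\end{equation}
We take $\eps_0$ so small that $\id+v$ is a diffeomorphism whenever $\|v\|\le\eps_0$.

\item[(S3)] Let $q:=\min(p,2)>1$. There is $K$ such that, for every $x\in W$, some bounded linear functional $\ell_x$ satisfies
$$\|x+y\|^q\le\|x\|^q+\ell_x(y)+K\|y\|^q\qquad\text{for all }y\in W.$$
This is the uniform smoothness of $L^p$ spaces; see \cite{Xu}.
\end{itemize}

\noindent\textbf{\emph{From $\R^n$ to manifolds.}} Each chart $U\simeq\R^n$ of $M$ gives a copy $G_U$ of $G$ inside $G(M)$. We recall the classical argument (compare \cite{Ep}).

\begin{lem}\label{l:simple}
The subgroups $G_U$ generate $G(M)$. Every nontrivial normal subgroup of $G(M)$ contains all the groups $[G_U,G_U]$. In particular, if $G$ is perfect, then $G(M)$ is simple.
\end{lem}

\begin{proof}
Given a compactly supported isotopy, choose smooth functions $\rho_1,\dots,\rho_l$, each compactly supported in a chart, whose sum is $1$ on the support of the isotopy. After cutting the isotopy, it suffices to treat a map $f$ that is $C^1$ close to the identity. Write $f=\exp X$ for a Riemannian exponential, and let $f_j:=\exp((\rho_1+\dots+\rho_j)X)$. Then $f_{j-1}^{-1}f_j$ is supported in the support of $\rho_j$ and is $C^1$ close to the identity. The linear isotopy in the chart shows that it belongs to some $G_U$. The product of these maps is $f$.

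Next, a nontrivial element $g$ of a normal subgroup displaces some ball $B$ from itself. For $a,b\in G(M)$ supported in $B$, the normal subgroup contains $[[a,g],b]=[a,b]$. Since $M$ is connected, any compact subset of a chart $U$ can be moved into $B$ by a smooth element of $G(M)$. This proves the second claim.
\end{proof}

\noindent\textbf{\emph{Juxtaposition.}} Let $A_j(x):=2^{-j}(x+12e_1)$ for $j\ge0$. The balls $A_j(B_3)$ are pairwise disjoint and shrink to the origin. Given a sequence $(h_j)_{j\ge0}$ of homeomorphisms supported in $B_3$, we denote by $\langle h_j\rangle_j$ the homeomorphism equal to $A_jh_jA_j^{-1}$ on each $A_j(B_3)$ and to the identity elsewhere. This operation respects termwise products. We call the sequence \emph{admissible} if $\langle h_j\rangle_j\in G$.

\begin{lem}\label{l:adm}
Let $(h_j)$ be a sequence of elements of $G$ supported in $B_3$.
\begin{enumerate}
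\item If $G=\Diff^{\ac}_c(\R)$ and $\sum_jV(h_j)<\infty$, then the sequence is admissible.
\item In the setting of Theorem \ref{t:B}, the sequence is admissible if $\sum_j2^{rj}|h_j|$ is small enough. If $\sum_j2^{rj}\|h_j-\id\|_{C^r}$ is small enough, then $\langle h_j\rangle_j\in[G,G]$.
\end{enumerate}
\end{lem}

\begin{proof}
For the first item, apply Lemma \ref{l:complete} to the finite juxtapositions, using the affine invariance of $V$. For the second, notice that
$$\langle h_j\rangle_j-\id=\sum_j2^{-j}(h_j-\id)\circ A_j^{-1}.$$
This series converges in $W$ (resp. in $C^r$) to a function of small norm. The linear isotopy to the identity then consists of diffeomorphisms. In the $C^r$ case we conclude by Mather's theorem.
\end{proof}

For $t\in\R^n$, let $g^{[t]}(x):=g(x-t)+t$. Fix a smooth function $\chi$ supported in $B_3$ and equal to $1$ on $B_2$. Fix also $t_0\in(0,1)$ such that $t_0\|D\chi\|_\infty\le1/2$. For $|t|\le t_0$, the map $T_t:=\id+\chi\, t$ is a diffeomorphism with $\|T_t-\id\|_{C^l}\le C_l|t|$ for every $l$. Moreover,
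$$g^{[t]}=T_t\,g\,T_t^{-1}\qquad\text{whenever $g$ is supported in }B_2.$$
The next statement allows us to perform infinitely many small translations at the price of finitely many commutators.

\begin{prop}\label{p:chain}
Let $N\ge1$. Suppose that a sequence $(h_j)_{j\geq0}$ in $G$ satisfies, for every $j$,
$$h_j=g_{j,N}\cdots g_{j,1},\qquad h_{j+1}=\big(k_{j,N}\,g_{j,N}^{[t_{j,N}]}\big)\cdots\big(k_{j,1}\,g_{j,1}^{[t_{j,1}]}\big),$$
where the $g_{j,i}$ and $k_{j,i}$ are supported in $B_2$ and $|t_{j,i}|\le t_0$. Assume that, for each $i$, the sequences $(g_{j,i})_j$ and $(T_{t_{j,i}})_j$ are admissible and $\langle k_{j,i}\rangle_j\in[G,G]$. Then $h_0\in[G,G]$.
\end{prop}

\begin{proof}
The maps $H:=\langle h_j\rangle_j$ and $H':=\langle h_{j+1}\rangle_j$ belong to $G$. Both are congruent modulo $[G,G]$ to the product of the $N$ elements $\langle g_{j,i}\rangle_j$. On the other hand, let $\sigma$ be a smooth element of $G$ equal to $x\mapsto x/2$ on $B_{15}$. Since $\sigma A_j=A_{j+1}$ on $B_3$, we have
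$$H=(A_0h_0A_0^{-1})\,(\sigma H'\sigma^{-1}).$$
Hence $A_0h_0A_0^{-1}$ lies in $[G,G]$, and so does $h_0$.
\end{proof}

\section{Truncating the cocycle: a proof of Theorem \ref{t:A}}\label{s:A}

For $y\in\R$ and $\lambda>0$, let $[y]_\lambda:=\max(-\lambda,\min(y,\lambda))$. The \emph{excess} of $u\in L^1_c(M)$ is the bounded continuous function
$$E_u(\lambda):=\int_M\big(u-[u]_\lambda\big),\qquad\lambda\ge1.$$
Let $\mathcal Q$ be the space of bounded continuous functions on $[1,\infty)$ modulo those that are integrable for the measure $d\lambda/\lambda$. We denote by $\Lambda(u)\in\mathcal Q$ the class of $E_u$.

\begin{prop}\label{p:Lambda}
The map $\Lambda$ is linear. Moreover, $\Lambda(g^*u)=\Lambda(u)$ for every compactly supported, orientation-preserving $C^1$ diffeomorphism $g$.
\end{prop}

For a fixed $\lambda$, truncation is neither linear nor equivariant. The point is that its defect is integrable over all levels.

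\begin{lem}\label{l:defect}
For all $y,z\in\R$ and $a\geq0$,
\begin{align}
\int_0^\infty\big|[y+z]_\lambda-[y]_\lambda-[z]_\lambda\big|\,\frac{d\lambda}\lambda&\le3\,(|y|+|z|),\label{e:add}\\
\int_0^\infty\big|[ay]_\lambda-a[y]_\lambda\big|\,\frac{d\lambda}\lambda&\le(1+a)^2\,|y|.\label{e:mult}
\end{align}
\end{lem}

\begin{proof}
The first absolute value is at most $3\lambda$, and it vanishes for $\lambda\ge|y|+|z|$. The second is at most $(1+a)\lambda$, and it vanishes for $\lambda\ge(1+a)|y|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:Lambda}]
By \eqref{e:add} and Fubini's theorem,
$$\int_1^\infty|E_{u+v}-E_u-E_v|\,\frac{d\lambda}{\lambda}\le3\big(\|u\|_{L^1}+\|v\|_{L^1}\big).$$
Thus $\Lambda$ is additive. In the same way, \eqref{e:mult} gives $\Lambda(au)=a\Lambda(u)$ for $a\ge0$, so $\Lambda$ is linear. A change of variable in the integral defining $E_u$ yields
$$E_{g^*u}(\lambda)-E_u(\lambda)=\int_M\Big(Dg\cdot[u\circ g]_\lambda-[Dg\cdot u\circ g]_\lambda\Big).$$
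We apply \eqref{e:mult} at each point $x$, with $a=Dg(x)$ and $y=u(g(x))$, and obtain
$$\int_1^\infty|E_{g^*u}-E_u|\,\frac{d\lambda}{\lambda}\le\int_M(1+Dg)^2\,|u\circ g|.$$
The right-hand side is finite because $Dg$ is bounded away from $0$ and $\infty$.
\end{proof}

It remains to see that $\Lambda$ is not zero. As usual, we write $u\in L\log L$ when $|u|\log^+|u|$ is integrable.

\begin{lem}\label{l:LlogL}
Let $u\in L^1_c(M)$. If $u\in L\log L$, then $\Lambda(u)=0$. The converse holds if $u$ is bounded from above or from below.
\end{lem}

\begin{proof}
We have $|E_u|\le E_{|u|}$, with equality for all large $\lambda$ when $u$ is bounded on one side. Moreover,
$$\int_1^\infty E_{|u|}\,\frac{d\lambda}\lambda=\int_{\{|u|>1\}}\big(|u|\log|u|-|u|+1\big).$$
This is finite exactly when $u\in L\log L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:A}]
Define $\Theta(f):=\Lambda(c(f))$. By \eqref{e:cocycle} and Proposition \ref{p:Lambda}, this is a homomorphism. By Lemmas \ref{l:realize} and \ref{l:LlogL}, its image is the vector space $\Lambda(L^1_c(M))$, whose cardinality is at most the continuum.

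For $0<\alpha\le1$, let $u_\alpha(x):=x^{-1}|\log x|^{-1-\alpha}$ on $(0,1/2)$, extended by zero. This function is integrable, but does not belong to $L\log L$. A nontrivial linear combination of the $u_\alpha$ is bounded away from the point $0$, and near this point it is asymptotic to a nonzero multiple of one of them. It is therefore bounded on one side and not in $L\log L$. By Lemma \ref{l:LlogL}, the vectors $\Lambda(u_\alpha)$ are linearly independent.

Finally, for $f$ of class $C^{\bv}$, let $c(f)$ be the density of the absolutely continuous part of the measure $D\log Df$. Since $C^1$ diffeomorphisms respect the Lebesgue decomposition of measures, \eqref{e:cocycle} still holds. The same formula thus extends $\Theta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:polish}]
By Lemma \ref{l:simple} and Mather's theorem, a nontrivial normal subgroup contains all smooth diffeomorphisms supported in arcs. These generate the group of smooth orientation-preserving diffeomorphisms, which is dense. This proves the first claim.

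Since $y\mapsto y-[y]_\lambda$ is $1$-Lipschitz, $E_{c(f)}(\lambda)$ depends continuously on $f$. By Fatou's lemma, each set
$$\Big\{f:\int_1^\infty|E_{c(f)}|\,\frac{d\lambda}\lambda\le m\Big\},\qquad m\in\mathbb N,$$
is closed. Their union is $\ker\Theta$. This is a proper dense subgroup, so it has empty interior. It is therefore meagre, and it contains the commutator subgroup. Composing $\Theta$ with a nonzero linear form on its image gives a homomorphism onto $\R$ that vanishes on a dense set.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:dist}]
Take $f_0$ with $\Theta(f_0)\ne0$. For a suitable rotation $R$, the map $f:=Rf_0$ has the prescribed rotation number, and $\Theta(f)=\Theta(f_0)$. Every $C^{\ac}$ circle diffeomorphism with irrational rotation number has vanishing asymptotic distortion \cite{Na}. On the other hand, Theorem \ref{t:A} provides a real-valued homomorphism $\vartheta$ on the $C^{\bv}$ group with $\vartheta(f)=1$. The length of $f^m$ as a word in a finite set $S$ is then at least $m/\max_S|\vartheta|$.
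\end{proof}

\section{Random translations: a proof of Theorem \ref{t:B}}\label{s:B}

We keep the notation of (S1)--(S3). The plan is to cut a diffeomorphism into $N$ pieces of comparable size and to translate each piece slightly. The average of the translates of a piece is smooth, so it can be removed by a smooth diffeomorphism. What is left has zero average, and (S3) lets us choose the translations so that the $N$ contributions largely cancel.

\begin{prop}\label{p:contract}
There are constants $C,\eps_1>0$ with the following property. Let $N\ge1$ and $0<\tau\le t_0$, and let $h\in G$ be supported in $B_\rho$, where $\rho+\tau\le2$. Assume that $|h|\le\eps_1\tau^{r+1}$. Then there exist a factorization $h=g_N\cdots g_1$ into elements supported in $B_\rho$, smooth diffeomorphisms $k_i$ supported in $B_{\rho+\tau}$, and vectors $t_i\in B_\tau$, such that
$$|g_i|\le C|h|,\qquad\|k_i-\id\|_{C^r}\le C\tau^{-r-1}|h|,$$
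and
$$\Big|\big(k_Ng_N^{[t_N]}\big)\cdots\big(k_1g_1^{[t_1]}\big)\Big|\le C\,N^{\frac1q-1}\,|h|.$$
\end{prop}

\begin{proof}
All constants below depend only on $n,s,p,r$. Let $\eta:=|h|$, $u:=h-\id$ and $H_i:=\id+\frac iNu$. We take $\eps_1\le\min(1,\eps_0/C_0)$ and define
$$g_i:=H_iH_{i-1}^{-1}=\id+v_i,\qquad\text{where }\ v_i=\tfrac1N\,u\circ H_{i-1}^{-1}.$$
By \eqref{e:comp}, we have $\|v_i\|\le C_0\eta/N\le\eps_0$. Notice that $g_i^{[t]}=\id+v_i^t$, with $v_i^t:=v_i(\cdot-t)$.

Fix a smooth probability density $\varphi$ supported in $B_1$, and let $\varphi_\tau:=\tau^{-n}\varphi(\cdot/\tau)$. Set
$$m_i:=v_i*\varphi_\tau=\int v_i^t\,\varphi_\tau(t)\,dt,\qquad k_i:=\id-m_i.$$
Then $\|m_i\|\le\|v_i\|$, so $k_i$ is a smooth diffeomorphism. Moreover,
$$\|m_i\|_{C^{r+1}}\le C\tau^{-r-1}\|v_i\|_\infty\le C\tau^{-r-1}\eta/N.$$
This gives the first two estimates of the statement. It also gives $\|Dm_i\|\le C/N$, by (S1) and the hypothesis on $\eta$.

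For $t\in B_\tau$ we have
$$k_i\,g_i^{[t]}=\id+(v_i^t-m_i)+e_i^t,\qquad e_i^t:=-\int_0^1\big(Dm_i\circ(\id+\theta v_i^t)\big)\,v_i^t\,d\theta.$$
By (S1) and \eqref{e:comp}, the error satisfies $\|e_i^t\|\le C\|Dm_i\|\,\|v_i\|\le C\eta/N^2$.

We now choose the $t_i$ one after another. Let $F_0:=\id$ and $F_i:=k_i\,g_i^{[t_i]}F_{i-1}$. Then $F_i-\id=X_i+Z_i$, where $X_0=Z_0=0$ and
$$X_i=X_{i-1}+Y_i(t_i),\qquad Y_i(t):=(v_i^t-m_i)\circ F_{i-1},\qquad Z_i=Z_{i-1}+e_i^{t_i}\circ F_{i-1}.$$
As long as $|F_{i-1}|\le\eps_0$, inequality \eqref{e:comp} gives
$$\|Y_i(t)\|\le C\eta/N,\qquad\|Z_i-Z_{i-1}\|\le C\eta/N^2.$$
By induction, $|F_i|\le2C\eta\le\eps_0$ for all $i\le N$ and all choices of the $t_i$, provided $\eps_1$ is small enough.

Once $t_1,\dots,t_{i-1}$ are fixed, composition with $F_{i-1}$ is a bounded linear operator that does not depend on $t$. Hence
$$\int\ell_{X_{i-1}}\big(Y_i(t)\big)\,\varphi_\tau(t)\,dt=0.$$
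We can thus choose $t_i\in B_\tau$ such that $\ell_{X_{i-1}}(Y_i(t_i))\le0$. By (S3),
$$\|X_i\|^q\le\|X_{i-1}\|^q+K(C\eta/N)^q.$$
Summing over $i$, we get $\|X_N\|\le C N^{\frac1q-1}\eta$. Since $\|Z_N\|\le C\eta/N$, the last estimate follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:B}]
By Lemma \ref{l:simple}, it suffices to show that $G$ is perfect. Any compactly supported isotopy can be conjugated into $B_1$ and then, by (S2), cut into arbitrarily small pieces. So it is enough to prove that $h_0\in[G,G]$ whenever $h_0$ is supported in $B_1$ and $|h_0|$ is small.

Since $q>1$, we can fix $N$ such that $CN^{\frac1q-1}\le4^{-r(r+2)}$, where $C$ is the constant of Proposition \ref{p:contract}. Let $0<\delta\le t_0/2$ and $\tau_j:=4^{-rj}\delta$, so that $\sum_j\tau_j\le1$. Assume that $|h_0|\le\eps_1\delta^{r+2}$.

We apply the proposition repeatedly, with $\tau=\tau_j$ at step $j$. This produces $h_j$, $g_{j,i}$, $k_{j,i}$ and $t_{j,i}$ related as in Proposition \ref{p:chain}. By induction, $h_j$ is supported in the ball of radius $1+\tau_0+\dots+\tau_{j-1}$ and satisfies $|h_j|\le\eps_1\tau_j^{r+2}$, so the process never stops. The quantities
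$$|g_{j,i}|,\qquad|T_{t_{j,i}}|,\qquad\|k_{j,i}-\id\|_{C^r}$$
are all bounded by $C'\tau_j$, with $C'$ independent of $j$ and $\delta$. Since $\sum_j2^{rj}\tau_j\le2\delta$, Lemma \ref{l:adm} shows that the hypotheses of Proposition \ref{p:chain} hold when $\delta$ is small. Therefore $h_0\in[G,G]$.
\end{proof}

\section{The $L\log L$ threshold: a proof of Theorem \ref{t:C}}\label{s:C}

The converse assertion of Theorem \ref{t:C} follows from Lemma \ref{l:LlogL}, since $\Theta$ vanishes on commutators and $Df$ is bounded away from $0$ and $\infty$.

For the direct assertion, we first reduce to the line. Given a circle diffeomorphism satisfying \eqref{e:LlogL}, compose it with a smooth one so that it fixes two points with derivative $1$. The result is a product of two $C^{\ac}$ diffeomorphisms supported in arcs, both satisfying \eqref{e:LlogL}. The smooth factor is a product of commutators by Theorem \ref{t:B}. From now on, $G=\Diff_c^{\ac}(\R)$.

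Translations no longer make $V$ decrease by a definite factor. They do, however, spread the affine derivative without increasing its $L^1$ norm. A piece of height $H$ gets flattened in about $\log H$ steps, and this is the origin of condition \eqref{e:LlogL}.

\begin{lem}\label{l:spread}
There is $\eps_2\in(0,t_0]$ with the following property. Let $h\in G$ be supported in $B_\rho$, with $c(h)\in L^2$ and $V(h)\le\eps$, where $0<\eps\le\eps_2$. Then there exist a factorization $h=ba$ into elements supported in $B_\rho$ and a number $t\in[0,\eps]$ such that
$$V(a)+V(b)=V(h),\qquad\big\|c(b^{[t]}a)\big\|_{L^2}^2\le\tfrac34\|c(h)\|_{L^2}^2+\eps.$$
In particular, $V(b^{[t]}a)\le\eps$, and $b^{[t]}a$ is supported in $B_{\rho+\eps}$.
\end{lem}

\begin{proof}
Let $a:=(\id+h)/2$ and $b:=ha^{-1}$. With $w:=Dh/(1+Dh)\in(0,1)$, we have
$$c(a)=w\,c(h),\qquad a^*c(b)=(1-w)\,c(h).$$
This gives $V(a)+V(b)=V(h)$. Next,
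$$c(b^{[t]}a)=c(a)+a^*\big(c(b)(\cdot-t)\big).$$
If $\eps_2$ is small, then $Da$ is uniformly close to $1$ and $w$ is uniformly close to $1/2$. The square of the $L^2$ norm of each of the two terms is then at most $\frac38\|c(h)\|^2_{L^2}$, for every $t$. As $Da\le2$, the mean over $t\in[0,\eps]$ of twice their inner product is at most
$$\frac2\eps\int_0^\eps\!\!\int_\R|c(a)(x)|\,\big|c(b)(a(x)-t)\big|\,Da(x)\,dx\,dt\le\frac4\eps\,V(a)\,V(b)\le\eps.$$
It remains to choose a value of $t$ for which this term does not exceed its mean.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:C}]
Let $f\in G$ satisfy \eqref{e:LlogL}. After an affine conjugacy, we may assume that it is supported in $B_1=[-1,1]$.

\medskip
\noindent\emph{Cutting $f$ by height.} Let $u:=D^2f$, and let $d_m$ be the integral of $|u|$ over $\{|u|>\exp(2^m)\}$. Then
$$\sum_{m\ge0}2^md_m\le2\int|u|\log^+|u|<\infty.$$
Notice that $\int u=\int xu=0$. Let $u_m$ be the sum of $u\cdot1_{\{|u|\le\exp(2^m)\}}$ and of the affine function on $[-1,1]$ for which $\int u_m=\int xu_m=0$. The coefficients of this affine function are $O(d_m)$. Let $F_m$ be the $C^1$ map equal to the identity outside $[-1,1]$ with $D^2F_m=u_m$. We have
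$$\|DF_m-Df\|_\infty\le\|u_m-u\|_{L^1}=O(d_m).$$
Hence, for large $m$, the map $F_m$ belongs to $G$, and
$$\|c(F_m)-c(f)\|_{L^1}=O(d_m),\qquad\|c(F_m)\|_\infty=O(\exp(2^m)).$$
Put $f_m:=F_mF_{m-1}^{-1}$. By \eqref{e:cocycle} and \eqref{e:metric}, there is a constant $C$ such that the numbers $\eps_m:=Cd_{m-1}+4^{-m}$ satisfy
$$V(f_m)\le\eps_m,\qquad\|c(f_m)\|^2_{L^2}\le C\exp(2^{m+1}),\qquad\sum_m2^m\eps_m<\infty.$$

\noindent\emph{Flattening each piece.} Let $J_m:=8\cdot2^m$. Since $(3/4)^8<e^{-2}$, we can fix $m_0$ such that $F_m\in G$ for $m\ge m_0$ and, for all $m>m_0$,
$$\eps_m\le\eps_2,\qquad J_m\eps_m\le1,\qquad(3/4)^{J_m}\,C\exp(2^{m+1})\le\eps_m.$$
For each $m>m_0$, apply Lemma \ref{l:spread} successively $J_m$ times, with $\eps=\eps_m$. We obtain elements
$$f_m=f_{m,0},\ f_{m,1},\ \dots,\ f_{m,J_m}=:\hat f_m,$$
all supported in $B_2$, such that $V(f_{m,l})\le\eps_m$ and $\|c(\hat f_m)\|_{L^2}^2\le5\eps_m$.

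For $m\ge m_0$, let
$$R_m:=fF_m^{-1}=\lim_{l\to\infty}f_l\cdots f_{m+1},\qquad\hat R_m:=\lim_{l\to\infty}\hat f_l\cdots\hat f_{m+1}.$$
The second limit exists by \eqref{e:metric} and Lemma \ref{l:complete}. The partial products have uniformly bounded derivatives, and $\sum_l\sqrt{\eps_l}<\infty$ because $\eps_l=O(2^{-l})$. By \eqref{e:cocycle}, their affine derivatives converge in $L^2$ as well. Thus $\hat R_m$ is of class $W^{2,2}$, and so is $F_m$. By Theorem \ref{t:B} with $n=1$ and $s=p=2$, both $\hat R_{m_0}$ and $F_{m_0}$ lie in $[G,G]$. Since $f=R_{m_0}F_{m_0}$, we are left with showing that
$$h_0:=R_{m_0}\hat R_{m_0}^{-1}\in[G,G].$$

\noindent\emph{Assembling the steps.} For $m>m_0$, consider the finite sequence
$$R_m\,f_{m,l}\,\hat R_{m-1}^{-1},\qquad0\le l\le J_m.$$
It starts at $R_{m-1}\hat R_{m-1}^{-1}$ and ends at $R_m\hat R_m^{-1}$. These sequences therefore concatenate into a single one, $(h_j)_{j\ge0}$. Each of the $J_m$ steps of the $m$-th block has the form
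$$R_m\cdot b\cdot\big(a\hat R_{m-1}^{-1}\big)\ \longmapsto\ R_m\cdot b^{[t]}\cdot\big(a\hat R_{m-1}^{-1}\big),$$
with $V(a)$, $V(b)$ and $|t|$ at most $\eps_m$. This is the situation of Proposition \ref{p:chain}, with $N=3$ and all the $k_{j,i}$ trivial.

Let $\bar\eps_m:=\sum_{l\ge m}\eps_l$. In a step of the $m$-th block, the value of $V$ on each of the three factors and on $T_t$ is $O(\bar\eps_m)$. Moreover,
$$\sum_mJ_m\,\bar\eps_m\le16\sum_l2^l\eps_l<\infty.$$
By Lemma \ref{l:adm}, all the sequences involved are admissible. Proposition \ref{p:chain} gives $h_0\in[G,G]$, which finishes the proof.
\end{proof}

\begin{rem}
No weaker integrability condition can replace \eqref{e:LlogL}. Indeed, let $u\geq0$ be any element of $L^1_c(M)$ outside $L\log L$. Lemma \ref{l:realize} provides $f$ with $c(f)-u$ bounded, and this $f$ is not a product of commutators.
\end{rem}

By \eqref{e:cocycle}, the affine derivative of a product of commutators is a finite sum of coboundaries. Theorem \ref{t:C} and Lemma \ref{l:LlogL} give the converse when $D^2f$ is bounded on one side.

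\begin{qs}
Is every $f\in\Diff_c^{\ac}(M)$ for which $c(f)$ is a finite sum of coboundaries a product of commutators?
\end{qs}

\section{Back to $p=1$: a proof of Theorem \ref{t:D}}\label{s:D}

In view of Theorems \ref{t:A} and \ref{t:B} and Lemma \ref{l:simple}, only the next statement remains to be proved. The method is Mather's \cite{Ma1}, with an Orlicz norm in the place of a modulus of continuity.

\begin{prop}
For $k\ge3$, the group $G=\Diff_c^{k,1}(\R)_0$ is perfect.
\end{prop}

\begin{proof}
Let $f\in G$, which we may assume to be supported in $[0,1]$. By de la Vall\'ee-Poussin's criterion, there is an increasing convex function $\Phi$ on $[0,\infty)$ with $\Phi(0)=0$, $\Phi(1)=1$ and $\Phi(y)/y\to\infty$, such that $\Phi(|D^kf|)$ is integrable. The norm
$$\|w\|_\Phi:=\inf\Big\{t>0:\int_0^1\Phi(|w|/t)\le1\Big\}$$
lies between the $L^1$ and $L^\infty$ norms on $[0,1]$. If $g$ is a diffeomorphism of $[0,1]$ with $Dg\ge1/L$, where $L\ge1$, then $\|w\circ g\|_\Phi\le L\|w\|_\Phi$. For $h\in G$ supported in $[0,1]$, we put $|h|_\Phi:=\|D^kh\|_\Phi$. This bounds the derivatives of $h-\id$ of order at most $k-1$ in the uniform norm.

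The chain rule reads
\begin{equation}\label{e:faa}
D^k(gh)=(D^kg\circ h)\,(Dh)^k+(Dg\circ h)\,D^kh+Q.
\end{equation}
Here $Q$ is a polynomial in the derivatives of order less than $k$, and each of its monomials contains at least two derivatives of order at least $2$. Consequently,
$$|gh|_\Phi\le C(|g|_\Phi+|h|_\Phi),\qquad|h^{-1}|_\Phi\le C|h|_\Phi$$
when the right-hand sides are small. Let $H_i:=\id+\frac iN(f-\id)$. By \eqref{e:faa} again, the factors $H_iH_{i-1}^{-1}=\id+\frac1N(f-\id)\circ H_{i-1}^{-1}$ of $f$ have size $O(1/N)$ for $|\cdot|_\Phi$. We may thus assume, keeping the same $\Phi$, that $|f|_\Phi$ is as small as we wish.

\medskip
\noindent\emph{A contracting operator.} Fix an integer $\nu\ge2$, and let $h$ be supported in $[0,1]$, with $|h|_\Phi$ small. Let $x_i:=i/\nu$ and $I_i:=[x_{i-1},x_i]$, and let $P_i$ be the Taylor polynomial of order $k-1$ of $h$ at $x_i$. Fix a smooth function $\psi$ on $[0,1]$ equal to $0$ near $0$ and to $1$ near $1$. Define $S$ as the identity outside $[0,1]$, and by
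$$S(x):=P_{i-1}(x)+\psi\big(\nu(x-x_{i-1})\big)\,(P_i-P_{i-1})(x)\qquad\text{for }x\in I_i.$$
This map is smooth. By Taylor's formula, on $I_i$ and for $j<k$,
$$|D^j(P_i-P_{i-1})|\le C\nu^{j+1-k}\int_{I_i}|D^kh|.$$
Hence $|D^kS|\le C\nu\int_{I_i}|D^kh|$ on $I_i$. Jensen's inequality gives $|S|_\Phi\le C|h|_\Phi$, with $C$ independent of $\nu$. In particular, $S$ is a diffeomorphism, and it lies in $[G,G]$ by Mather's theorem.

The map $\hat h:=S^{-1}h$ satisfies $|\hat h|_\Phi\le C|h|_\Phi$ and is tangent to the identity to order $k-1$ at every $x_i$. It is therefore a product of elements of $G$ supported in the intervals $I_i$. Conjugate the $i$-th one by the affine map sending $I_i$ onto $[0,1]$, and call the result $g_i$. Then
$$D^kg_i=\nu^{1-k}w_i,\qquad\text{where }\ w_i(x):=D^k\hat h\big(x_{i-1}+x/\nu\big)\ \text{ for }x\in[0,1].$$
The map $\Psi(h):=g_\nu\cdots g_1$ is supported in $[0,1]$ and is congruent to $h$ modulo $[G,G]$.

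If $|h|_\Phi$ is small in terms of $\nu$, all products of consecutive $g_i$ have derivative in $[1/2,2]$. Writing $\bar g_i:=g_{i-1}\cdots g_1$, we deduce from \eqref{e:faa} that
$$|D^k\Psi(h)|\le2^{k+1}\,\nu^{2-k}\cdot\frac1\nu\sum_{i=1}^\nu|w_i\circ\bar g_i|+C(\nu)\,|h|_\Phi^2.$$
By convexity, for every $t>0$,
$$\int_0^1\Phi\Big(\frac1{\nu t}\sum_i|w_i\circ\bar g_i|\Big)\le\frac2\nu\sum_i\int_0^1\Phi(|w_i|/t)=2\int_0^1\Phi(|D^k\hat h|/t).$$
We conclude that
\begin{equation}\label{e:Psi}
|\Psi(h)|_\Phi\le C\nu^{2-k}|h|_\Phi+C(\nu)\,|h|_\Phi^2.
\end{equation}

\noindent\emph{The fixed point.} For small $\eps>0$, let $\mathcal K$ be the set of $h\in G$ supported in $[0,1]$ with $|h|_\Phi\le\eps$. This set is convex. The functions $D^kh$, for $h\in\mathcal K$, are uniformly integrable, so $\mathcal K$ is relatively compact in the $C^{k-1}$ topology. It is also closed, by the Dunford--Pettis theorem and the weak lower semicontinuity of convex integrals.

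Since $k\ge3$, estimate \eqref{e:Psi} allows us to choose first $\nu$ and then $\eps$ so that $h\mapsto\Psi(fh)$ sends $\mathcal K$ into itself whenever $|f|_\Phi\le\eps$. This map is continuous in the $C^{k-1}$ topology, as it only involves compositions, inverses, rescalings and jets of order $k-1$. By Schauder's theorem, it has a fixed point $h$. Then $h$ is congruent to $fh$ modulo $[G,G]$, that is, $f\in[G,G]$.
\end{proof}

In dimension $n$, the group that plays the role of $\Diff_c^{\ac}(\R)$ is the one of class $W^{n+1,1}$. It consists of $C^1$ maps, and the $L^1$ norm of the top derivative is unchanged under conjugacy by homotheties. However, we know of no scalar cocycle that could replace the affine derivative there.

\begin{qs}
Is $\Diff_c^{n+1,1}(\R^n)_0$ perfect for $n\ge2$?
\end{qs}

\end{document}
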